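\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\RR}{\mathbf R}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Rr}{\mathcal R}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Trombones as Singularity Models]{Ancient Trombones as Singularity Models for Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

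\begin{abstract}
We prove that a connected, embedded, non-planar ancient mean curvature flow in $\RR^3$ that splits off a line is a blowup of a smooth flow of closed immersed surfaces if and only if it has finite entropy. In particular, the cylinders over the paperclip and over the embedded ancient trombones of Angenent and You all occur at the first singular times of flows of immersed tori. Thus singularity models of closed surfaces in $\RR^3$ need not be solitons, and those that are not form families of arbitrarily large dimension.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M(t)$, $t<T$, be a smooth mean curvature flow of closed immersed surfaces in $\RR^3$. A non-planar ancient flow $\widehat M(t)$, $t\le 0$, is called a {\bf blowup} of $M(\cdot)$ if there are points $p_j\to p$, times $t_j\uparrow T$, and scales $\lambda_j\to0$ for which the flows
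\begin{equation}\label{rescale}
   t\mapsto \lambda_j^{-1}\bigl(M(t_j+\lambda_j^2t)-p_j\bigr)
\end{equation}
converge smoothly to $\widehat M(\cdot)$. We call an ancient flow a {\bf soliton} if its time slices are all similar to each other. We say that it {\bf splits} if, in suitable coordinates, it has the form $\RR\times\Gamma_t$, where $\Gamma_t$ is a curve shortening flow in the plane.

In their paper on Scherk-like translators, Hoffman, Mart\'in, and White~\cite{HMW} single out the problem of deciding which ancient flows are blowups. They note that finite entropy is necessary, and they raise the possibility that collapsed examples, such as their pitchforks, occur in flows of immersed surfaces. In this paper we solve the problem for connected, embedded ancient flows that split: for such flows, finite entropy is also sufficient. Apart from the round cylinder and the grim reaper surface, none of the resulting blowups is a soliton. Theorem~\ref{main} and its two corollaries contain the precise statements.

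We first review what is known about blowups and about ancient curves. The remaining sections are devoted to constructing the flows.

\section*{Solitons and Blowups}

By Huisken's monotonicity formula~\cite{Hui}, rescaling about a fixed point of spacetime produces shrinking solitons. For the realization of prescribed shrinkers in this way, see~\cite{CLSZ}. Rescaling about moving points can also produce translators. The bowl soliton appears at the degenerate neckpinches of Angenent and Vel\'azquez~\cite{AV2}, and the grim reaper appears when a loop contracts to a cusp~\cite{Ang, AV1}.

Whether every blowup is a soliton is a well-known question; see~\cite{CHH} and~\cite[Problem~5.5]{Has}, where it is discussed for embedded surfaces. We show that for immersed surfaces the answer is no. As far as we know, these are the first connected, embedded blowups of closed surfaces in $\RR^3$ that are not solitons.

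Our flows have tangent flows of multiplicity at least two, which Bamler and Kleiner~\cite{BK} have ruled out for embedded surfaces. So our results do not bear on the question for embedded flows. They also do not apply to the pitchforks themselves, which do not split.

\section*{Ancient Curves}

We use coordinates $(x,y,z)$ in $\RR^3$, and our curves lie in the $yz$-plane. The {\bf grim reaper} is the curve
\[
   G(\sigma)=(Y_0(\sigma),Z_0(\sigma))=(\arctan\sinh\sigma,\ -\log\cosh\sigma).
\]
It is parametrized by arclength, has unit normal $\nn=(\tanh\sigma,\sech\sigma)$, is asymptotic to the lines $y=\pm\pi/2$, and moves downward with unit speed. The {\bf paperclip} is the convex ancient solution $\cos y=e^t\cosh z$, $|y|<\pi/2$. In the distant past, it looks like two grim reapers approaching each other.

Angenent and You~\cite{AY} found that any finite chain of grim reapers, pointing alternately up and down, can be glued along common asymptotes to form an ancient solution. When the asymptotes occur in increasing order, the solution is a graph over an interval of the $y$-axis and is called a {\bf graphical trombone}. Choi, Seo, Su, and Zhao proved that there are no further embedded examples of finite entropy:

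\begin{theorem}[Classification Theorem]\cite[Theorem~1.1]{CSSZ}\label{classification}
A connected, embedded, smooth ancient curve shortening flow in $\RR^2$ with finite entropy is a static line, a shrinking circle, a grim reaper, a paperclip, or one of the graphical trombones of Angenent and You.
\end{theorem}

\section{The Main Theorem}

We first specify the ancient curves to which the construction applies. They need not be embedded.

\begin{definition}\label{trombone}
An {\bf open chain} consists of numbers $a_0,\dots,a_m$ with $a_i\ne a_{i-1}$, together with numbers $c_1,\dots,c_m$, where $m\ge1$. A {\bf closed chain} is the same, except that $m$ is even, $a_m=a_0$, and indices are taken modulo $m$. Let $b_i=|a_i-a_{i-1}|/\pi$, and consider the moving grim reapers
\begin{equation}\label{chain}
   y=\tfrac12(a_{i-1}+a_i)+b_iY_0(\sigma),\qquad
   z=(-1)^i\bigl(c_i-t/b_i+b_iZ_0(\sigma)\bigr).
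\end{equation}
For $t\ll0$, the $i$-th and $(i+1)$-st of these each have a branch that crosses the strip $|z|\le1$ exponentially close to the line $y=a_i$. Joining these branches in the strip by a fixed cutoff function gives an immersed curve $\Gamma^*_t$.

A {\bf trombone} is a complete curve shortening flow $\Gamma_t$, $t\le0$, of bounded curvature with the following property. For some chain, some $\delta>0$, and all $t\ll0$, the curve $\Gamma_t$ is the normal graph over $\Gamma^*_t$ of a function that is $O(e^{\delta t})$ together with all of its derivatives.
\end{definition}

We say that the chain has $n$ {\bf sheets}, where $n=m+1$ if it is open and $n=m$ if it is closed.

\begin{remark}\label{examples}
The grim reaper is a trombone with $m=1$. The explicit formula shows that the paperclip, stopped at any time before its extinction, is a closed trombone with $m=2$. The graphical trombones also satisfy Definition~\ref{trombone}. Indeed, it is shown in~\cite[\S3]{AY} that they exist for all time and that, for $t\ll 0$, they have uniformly bounded curvature and lie within distance $Ce^{\delta t}$ of $\Gamma^*_t$. The bounds on derivatives follow by interpolation and interior estimates.
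\end{remark}

\begin{theorem}\label{main}
For every trombone $\Gamma_t$, there is a smooth mean curvature flow $M(t)$, $t_0<t<0$, of immersed tori in $\RR^3$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item The flow $\RR\times\Gamma_t$ is a blowup of $M(\cdot)$. In fact, if $x_j\downarrow0$, then the flows~\eqref{rescale} with
\[
   p_j=(x_j,0,0),\qquad \lambda_j=x_j^{40},\qquad t_j=-\lambda_j^3
\]
converge to $\RR\times\Gamma_t$ smoothly on compact subsets of $\RR^3\times(-\infty,0]$.
\item The origin is the only singular point at time $0$. The tangent flow there is the plane $y=0$ with multiplicity $n$.
\item The maximum curvature of $M(t)$ is comparable to $|t|^{-2/3}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{iff}
A connected, embedded, non-planar ancient flow in $\RR^3$ that splits is a blowup of a flow of closed immersed surfaces if and only if it has finite entropy.
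\end{corollary}

\begin{proof}
Necessity follows from the monotonicity formula. Conversely, $\Gamma_t$ and $\RR\times\Gamma_t$ have the same entropy, so Theorem~\ref{classification} applies. The shrinking cylinder is a blowup of a thin torus of revolution. The remaining cases are covered by Remark~\ref{examples} and Theorem~\ref{main}.
\end{proof}

\begin{corollary}
There are connected, embedded blowups of closed immersed surfaces in $\RR^3$ that are not solitons. Even modulo rigid motions, parabolic dilations, and time translations, they contain families of arbitrarily large dimension.
\end{corollary}

\begin{proof}
Consider a graphical trombone with $m\ge2$. As $t\to-\infty$, its curvature concentrates near $m$ tips, where it tends to the values $1/b_i$, while consecutive tips move infinitely far apart. So its time slices are not all similar. The $m-1$ ratios $b_i/b_1$ are arbitrary, and the flow determines them up to reversing the chain.
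\end{proof}

\section*{The Idea of the Construction}

Near the origin, $M(t)$ will consist of $n$ graphs
\[
    y\approx a_i\,(x^{40}+z^2+2t),
\]
with consecutive graphs joined along folds whose cross sections are small grim reapers. The graphs cross each other near the curve $x^{40}+z^2=-2t$. A fold moves with speed inversely proportional to the gap that it spans. We arrange for all the folds to reach $z=0$ at nearly time $0$, simultaneously for all small $x$. In the slice $x=0$, the gaps have closed by then and a singularity forms. In a slice with $x\ne0$, the gaps are proportional to $x^{40}$, and the folds meet in the manner of a trombone of size $x^{40}$. Nothing is special about $40$; it is large enough to make differentiation in $x$ nearly harmless.

Each fold must arrive on schedule to within $o(x^{80})$. To achieve this, we construct in \S\ref{fold-section} and \S\ref{core-section} a moving surface whose error vanishes to arbitrarily high order at the singular point. In \S\ref{linear-section} we invert the linearized equation. The inverse loses about a third of the order of vanishing. Since the nonlinear terms double the order, that is good enough to produce an exact solution (\S\ref{exact-section}).

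Several of the ingredients have a history. The matching of translators to polynomial solutions of a linear equation goes back to~\cite{AV1, AV2}. Expansions about a one-dimensional profile, with a solvability condition at each order, are used in~\cite{dMS}. Removing the error of a very accurate approximate solution by a crude linear estimate is the strategy of~\cite{KST}, and solving the linear problem separately in inner and outer regions is in the spirit of~\cite{DPW}. Our $L^1$ estimates are linearized versions of the area estimates in~\cite{AY}.

Throughout, $\chi:\RR\to[0,1]$ is a fixed smooth, even function that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. We write $f\lesssim g$ if $f\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$. The trombone is fixed, and constants may depend on it.

\section{Folds}\label{fold-section}

In this section, we construct the sheets and the folds that join them.

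Consider a moving surface with unit normal $\nu$, normal velocity $V$, and mean curvature vector $H\nu$. We call $E=V-H$ its {\bf error}. Suppose the surface is parametrized as $X=(x,\gamma(\sigma,x,t))$, where $\gamma(\cdot,x,t)$ is a plane curve with unit normal $\nu_0$. Put $p=\gamma_x\cdot\nu_0$ and $\tau=\gamma_x\cdot\gamma_\sigma/|\gamma_\sigma|^2$. The tangent vectors $X_\sigma$ and $X_x-\tau X_\sigma$ are orthogonal, and therefore
\begin{equation}\label{error}
  \sqrt{1+p^2}\,E=\Bigl(\gamma_t-\frac{\gamma_{\sigma\sigma}}{|\gamma_\sigma|^2}
     -\frac{\gamma_{xx}-2\tau\gamma_{x\sigma}+\tau^2\gamma_{\sigma\sigma}}{1+p^2}\Bigr)\cdot\nu_0.
\end{equation}
In particular, for any $\ell>0$, the quantity $\ell E$ is a fixed smooth function of
\begin{equation}\label{normalized}
  \gamma_\sigma/\ell,\quad \gamma_{\sigma\sigma}/\ell,\quad \ell\gamma_t,\quad
  \gamma_x,\quad\gamma_{x\sigma},\quad\ell\gamma_{xx}.
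\end{equation}

For $t\le0$, set
\[
   \lambda=x^{40},\qquad d=(x^{60}-t)^{1/3},\qquad L=\log^2(1/d).
\]
We work where $0<d<d_0$, and we decrease $d_0$ finitely many times without comment.

\begin{definition}
Let $S^\alpha$ be the set of smooth functions $f(x,t)$ such that
\[
    |\partial_x^j\partial_t^kf|\le C_{jk}\,d^{\,\alpha-j/20-3k}\qquad\text{for all $j,k$.}
\]
For functions $f(\sigma,x,t)$ defined for $|\sigma|\le3L$, we define two more classes. We write $f\in P^\alpha$ if each derivative $\partial_\sigma^l\partial_x^j\partial_t^kf$ satisfies this bound with an additional factor of some power of $1+|\sigma|$. We write $f\in D^\alpha$ if each such derivative satisfies it with an additional factor of $e^{-s|\sigma|}$, for every $s<1$.
\end{definition}

Thus $x\in S^{1/20}$, $\lambda\in S^2$, $t\in S^3$, and $P^\alpha D^\beta\subset D^{\alpha+\beta}$. A function in $D^\alpha$ that vanishes for $|\sigma|\le L$ lies in $D^\beta$ for every $\beta$.

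By the Cauchy--Kovalevskaya Theorem, there is an analytic solution $y=u_i(x,z,t)$ of graphical mean curvature flow near $(0,0,0)$ with
\[
    u_i=a_i(\lambda+2t)\quad\text{and}\quad\partial_zu_i=0\qquad\text{on $z=0$.}
\]
We call its graph the {\bf $i$-th sheet}. The function $u_i$ is even in $z$. On $z=0$, the equation reads $u_t=u_{zz}+u_{xx}/(1+u_x^2)$. Hence
\begin{equation}\label{sheet}
    u_i=a_i(\lambda+z^2+2t)+x^{38}z^2\,u_i'+z^4\,u_i''
\end{equation}
for some analytic functions $u_i'$ and $u_i''$.

Now fix $i$, and write $b=b_i$ and $c=c_i$. We assume that $i$ is even; for odd $i$, one reflects in the plane $z=0$. Let
\[
   \bar u=\tfrac12(u_{i-1}+u_i),\qquad \tilde u=\pm\tfrac1\pi(u_i-u_{i-1}),
\]
where the sign is that of $a_i-a_{i-1}$.

A fold will be described by two functions: $B(x,t)$, with $B+t\in S^4$, and $\eta(\sigma,x,t)\in D^1$. Define its position $\zeta$ and its scale $w$ by
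\begin{equation}\label{zeta}
    b\,(\lambda\zeta+\zeta^3/3)=B,\qquad w=b\,(\lambda+\zeta^2).
\end{equation}
Here $\zeta$ is a smooth, weighted homogeneous function of $(\lambda,B)\ne(0,0)$, and $\lambda^{3/2}+|B|\approx d^3$. Consequently,
\[
   \zeta\in S^1,\qquad w\in S^2,\qquad w\approx d^2,\qquad w\zeta_t=B_t.
\]
Let $(Y,Z)=G+\eta\,\nn$. The {\bf fold} determined by $(B,\eta)$ is the moving surface
\begin{equation}\label{fold}
    z=\zeta+wZ,\qquad y=\bar u(x,z,t)+\tilde u(x,z,t)\,Y,\qquad |\sigma|\le3L.
\end{equation}
Points with $Y=\pm\pi/2$ lie on the two sheets. We write $\zeta_*$ and $w_*$ for the functions~\eqref{zeta} when $B=-t$.

\begin{theorem}\label{fold-theorem}
There are constants $k$ and $k'$ with the following property. For every $Q$, there is a fold with $E\in D^Q$ and with
\begin{equation}\label{B}
    B+t-\bigl(bc\,\lambda^2+k\lambda\zeta_*^2+k'\zeta_*^4\bigr)\in S^{4.8}.
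\end{equation}
\end{theorem}

The proof involves the Jacobi operator of the grim reaper,
\[
    \Jj\eta=\partial_\sigma(\eta_\sigma+\eta\tanh\sigma).
\]
Note that $\Jj\sech\sigma=0$ and that $\int_\RR\sech\sigma\,d\sigma=\pi$.

\begin{proof}
We start with $\eta=0$. Let $f_1,f_2$ be the functions in Lemma~\ref{expansion} below, and let $k_1,k_2$ be their integrals over $\RR$. By~\eqref{zeta}, the expression $k_1\zeta_*w_*+k_2t$ is a linear combination of $\lambda\zeta_*$ and $\zeta_*^3$. So we can choose $k$ and $k'$ such that $\Pi=bc\lambda^2+k\lambda\zeta_*^2+k'\zeta_*^4$ satisfies
\[
   \pi\,\frac{\partial\Pi}{\partial\zeta_*}=k_1\zeta_*w_*+k_2t.
\]
Since $\partial_t\zeta_*=-1/w_*$, this says that $\pi\Pi_t+k_1\zeta_*+k_2t/w_*=0$. Take $B=-t+\Pi$. Then $\zeta-\zeta_*$ and $t/w-t/w_*$ lie in $S^2$, so Lemma~\ref{expansion}(1) gives
\begin{equation}\label{start}
   wE\in D^1,\qquad \int\chi(\sigma/L)\,wE\,d\sigma\in S^{1.9}.
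\end{equation}

Now suppose we have a fold with $wE\in D^\beta$, where $\beta\ge1$. Let
\[
    f=\chi(\sigma/L)\,wE,\qquad \mu=\frac1\pi\int f\,d\sigma\in S^\beta.
\]
Since $f-\mu\sech\sigma$ has integral zero, its antiderivative $F=\int_{-\infty}^\sigma(f-\mu\sech)$ decays at both ends and lies in $D^\beta$. Hence
\[
    \dot\eta=\sech\sigma\int_0^\sigma F\cosh
\]
lies in $D^\beta$, and it solves $\Jj\dot\eta=f-\mu\sech\sigma$. By Lemma~\ref{antiderivative}, there is a function $\dot B$ with $\dot B_t=-\mu$ whose order exceeds that of $\mu$ by as nearly $3$ as we wish. Replace $(B,\eta)$ by $(B+\dot B,\eta+\dot\eta)$.

In the first step, $\beta=1$, and~\eqref{start} allows us to take $\dot B\in S^{4.8}$. By Lemma~\ref{expansion}(2), the new fold has $wE\in D^{1.9}$. In each later step, $\beta\ge1.9$, and we take $\dot B\in S^{\beta+2.9}\subset S^{4.8}$. Applying Lemma~\ref{expansion}(2) with $\beta-0.1$ in place of $\beta$, we see that the new fold has $wE\in D^{\beta+0.8}$. Finitely many steps give the theorem.
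\end{proof}

\begin{lemma}\label{expansion}
Suppose that $B+t\in S^4$ and $\eta\in D^1$.
\begin{enumerate}[\upshape(1)]
\item There are functions $f_1(\sigma),f_2(\sigma)\in D^0$, independent of $B$, such that if $\eta=0$, then
\[
    wE=(B_t+1)\sech\sigma+\zeta f_1+(t/w)f_2 \mod D^{1.9}.
\]
\item Let $\beta\ge1$, $\dot B\in S^{\beta+3}$, and $\dot\eta\in D^\beta$. Adding $(\dot B,\dot\eta)$ to $(B,\eta)$ changes $wE$ by
\[
    \dot B_t\sech\sigma-\Jj\dot\eta\mod D^{\beta+0.9}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\ell=w$ in~\eqref{normalized}. By the chain rule, those vectors are polynomials in the \emph{main variables}
\[
    B_t,\quad Y,\quad Y_\sigma,\quad Y_{\sigma\sigma},\quad Z_\sigma,\quad Z_{\sigma\sigma}
\]
and in the following \emph{small variables}. Here $u$ stands for $\bar u$ or $\tilde u$, and its partial derivatives are evaluated at the point $(x,z,t)$ given by~\eqref{fold}.
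\begin{enumerate}[\upshape(i)]
\item $ww_tZ$, $\tilde u/w-1$, and $u_z$. These lie in $P^1$.
\item $\zeta_x$, $w_x$, $w_xZ$, $u_x$, $wu_{xz}$, $w(Y,Z)_x$, and $w(Y,Z)_{x\sigma}$. These lie in $P^{0.95}$.
\item $w\zeta_{xx}$, $ww_{xx}Z$, $wu_t$, $wu_{xx}$, $wu_{zz}$, $w^2(Y,Z)_t$, and $w^2(Y,Z)_{xx}$. These lie in $P^2$.
\end{enumerate}
The stated orders follow from~\eqref{sheet}. Thus $wE$ is a smooth function of these variables. By symmetry under reflection in $x$, that function is unchanged when all the variables in (ii) change sign.

Next we account for the decay in $\sigma$. In the region $\pm\sigma\ge1$, deform $Y$ linearly to the constant $\pm\pi/2$, keeping $Z$ fixed. At the end of the deformation the surface lies in a sheet, so its error is zero. It follows that, in this region, $wE$ is a linear combination of
\[
   Y\mp\pi/2,\quad Y_\sigma,\quad Y_{\sigma\sigma},\quad wY_x,\quad wY_{x\sigma},\quad w^2Y_t,\quad w^2Y_{xx},
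\]
with coefficients that are smooth functions of the same variables. These factors lie in $D^0$. Therefore the terms and remainders in the expansions below lie in the classes $D^\alpha$, and not merely in $P^\alpha$.

When the small variables vanish, $wE=B_t\,\ee_z\cdot\nu_0-\kappa$, where $\kappa\nu_0$ is the curvature vector of $G+\eta\nn$. This is zero at $(B_t,\eta)=(-1,0)$, and its linearization there is
\[
    \dot B_t\sech\sigma-\dot\eta_\sigma\tanh\sigma-\dot\eta_{\sigma\sigma}-\dot\eta\sech^2\sigma
    =\dot B_t\sech\sigma-\Jj\dot\eta.
\]

To prove (1), expand to first order about this configuration. The variables in (ii) do not appear linearly, and the quadratic remainder has order at least $1.9$. By~\eqref{sheet} and~\eqref{zeta}, we have, modulo $P^{1.9}$,
\[
   ww_tZ=-2b\zeta Z,\qquad \tilde u/w-1=2b\,(t/w)+2b\zeta Z,\qquad \partial_zu_i=2a_i\zeta.
\]
This gives (1).

To prove (2), differentiate $wE$ along the segment $(B+s\dot B,\eta+s\dot\eta)$, $0\le s\le1$. We have $\partial_s\zeta=\dot B/w\in S^{\beta+1}$ and $\partial_sw\in S^{\beta+2}$. It follows that the $s$-derivative of each small variable lies in $P^{\beta+0.95}$. The $s$-derivatives of the main variables have order $\beta$, and their coefficients differ from those in the linearization above by terms of order $0.95$. Integrating in $s$ gives (2).
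\end{proof}

Finally, we truncate the folds of Theorem~\ref{fold-theorem}: for $\pm\sigma>0$, we replace $Y$ by
\[
    \pm\pi/2+\chi(\sigma/L)\,(Y\mp\pi/2).
\]
The change lies in every $D^\beta$, so we still have $E\in D^Q$. The fold now coincides with the sheets for $2L\le|\sigma|\le3L$.

\section{Inserting the Trombone}\label{core-section}

In this section, we assemble the sheets, the folds, and the trombone into an approximate solution.

For small $x\ne0$, let $\Lambda=\log^4(1/|x|)$, and introduce the rescaled variables
\[
    (\hat y,\hat z)=(y,z)/\lambda,\qquad \hat t=t/\lambda^2.
\]
The {\bf core} is the region
\[
    \Cc=\{-\Lambda^{3/2}\le\hat t\le0,\ |\hat z|\le\Lambda^3\}.
\]
There $d\approx x^{20}$. We will consider functions on $\Gamma_{\hat t}$ that depend on $x$ as a parameter. We write $f=O_*(|x|^\beta)$ if $f$ and all of its derivatives with respect to $\partial_s$, $\partial_{\hat t}$, and $x\partial_x$ are $O(|x|^\beta)$. Here $s$ is arclength on $\Gamma_{\hat t}$, and $\partial_{\hat t}$ follows the normal motion.

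Let
\[
    r=(x^2+y^2+z^2-t)^{1/2}.
\]
The {\bf cell} at a point of a moving surface is the intrinsic parabolic cylinder of radius $\epsilon_0r^{100}$ about that point, where $\epsilon_0$ is a small constant. Derivatives and H\"older norms on a cell are computed after rescaling it to unit size.

\begin{theorem}\label{approximate}
For every $Q\ge100$, there is a smooth family $\overline M(t)$, $t_1\le t<0$, of immersed tori with the following properties.
\begin{enumerate}[\upshape(1)]
\item Outside any neighborhood of the origin, it extends smoothly to $t=0$.
\item Near the origin and outside $\Cc$, it consists of sheets and folds as in \S\ref{fold-section}. In $\Cc$, its rescaled slices are the normal graphs over $\Gamma_{\hat t}$ of a function $v=O_*(|x|^{14})$.
\item The rescaled cells have uniformly bounded geometry. On them, $E$ and all of its derivatives are $O(r^Q)$.
\item If $A$ is the second fundamental form, then
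\begin{equation}\label{integrable}
    \bigl|HV-|A|^2\bigr|+(|H|+|V|)\,|\nu\cdot\ee_x|\lesssim|t|^{-2/5}.
\end{equation}
\end{enumerate}
\end{theorem}

Note that $|A|^2$ is as large as $|t|^{-4/3}$. The point of~\eqref{integrable} is that the combination $HV-|A|^2$ is integrable in time.

\begin{proof}
Take folds whose errors have order much larger than $Q$.

{\bf Step 1}: {\it The outer surface.} Suppose that $t<0$ and that $-t\ge\Lambda\lambda^2$; we regard the latter condition as vacuous if $x=0$. If $-t\ge x^{60}$, then $B\approx d^3$, so $\zeta/w\approx1/d$. If $-t\le x^{60}$, then $w\approx\lambda$ and $B\approx-t$, so $\zeta/w\gtrsim\Lambda\approx L^2$. In both cases $\zeta/w\gg L$, so each fold stays on its own side of the plane $z=0$. We join the $i$-th fold to the $(i+1)$-st by the part of the $i$-th sheet between them.

If the chain is open, we also include the two free ends of the sheets $0$ and $m$, out to a small fixed value of $|z|$. We include the parts of those ends with $|\hat z|\ge\Lambda^2$ even when $-t<\Lambda\lambda^2$. We call the result the outer surface.

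In $\Cc$, the quantities $t/\lambda^2$ and $\zeta_*/\lambda$ are bounded by powers of $\Lambda$. Also, the vector fields $\partial_{\hat t}$ and $x\partial_x$ of the rescaled variables are $\lambda^2\partial_t$ and $x\partial_x+80t\partial_t$, and these preserve each class $S^\alpha$. Hence~\eqref{sheet}, \eqref{zeta}, and~\eqref{B} show that
\[
    \zeta/\lambda-(c-\hat t/b),\qquad w/\lambda-b,\qquad u_i/\lambda-a_i,\qquad \eta
\]
are $O(x^{16})$ in $\Cc$, together with their rescaled derivatives. Compare this with~\eqref{chain}. For $\hat t\le-\Lambda$, the curves $\Gamma_{\hat t}$ and $\Gamma^*_{\hat t}$ differ by less than any power of $|x|$. By Lemma~\ref{ends}, the ends of $\Gamma_{\hat t}$ in $|\hat z|\ge\Lambda^2$ differ from their asymptotes by less than any power of $|x|$. So in the part of $\Cc$ where $\hat t\le-\Lambda$ or $|\hat z|\ge\Lambda^2$, the rescaled slices of the outer surface are normal graphs over $\Gamma_{\hat t}$ of a function $v_{\rm out}=O_*(|x|^{15})$.

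{\bf Step 2}: {\it Filling in the core.} Let
\[
   \Cc_j=\{\hat t\ge-j\Lambda,\ |\hat z|\le j\Lambda^2\},\qquad
   \theta_j=\chi\bigl(\hat t/(j\Lambda)\bigr)\,\chi\bigl(\hat z/(j\Lambda^2)\bigr).
\]
For fixed $j$ and small $x$, the set $\Cc_j$ lies well inside $\Cc$. We begin with $v=(1-\theta_2)v_{\rm out}$.

For any $v=O_*(|x|^{14})$, the corresponding slices have the form $\gamma=\lambda\hat\gamma(\sigma,x,t/\lambda^2)$, where $\sigma$ is a local parameter on $\Gamma$ comparable to arclength. Thus
\begin{equation}\label{slow}
    \gamma_x,\ \gamma_{x\sigma}=O_*(|x|^{38}),\qquad\gamma_{xx}=O_*(|x|^{37}).
\end{equation}
Since $\Gamma$ moves by curve shortening, \eqref{error} gives $\lambda E=O_*(|x|^{15})$ for our initial choice of $v$. It also shows that adding $\dot v=O_*(|x|^\beta)$ to $v$, where $\beta\ge14$, changes $\lambda E$ by
\begin{equation}\label{core-linear}
     (\partial_{\hat t}-\partial_s^2-\kappa^2)\dot v+O_*(|x|^{\beta+14}).
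\end{equation}
Here $\kappa$ is the curvature of $\Gamma_{\hat t}$.

Let $Q'$ be much larger than $Q$. Suppose that $\lambda E=O_*(|x|^\beta)$ in $\Cc$, with $\beta\ge15$, and that $\lambda E=O_*(|x|^{Q'})$ outside $\Cc_j$. Initially this holds with $\beta=15$ and $j=4$. Let $\dot v$ be the bounded solution of
\[
    (\partial_{\hat t}-\partial_s^2-\kappa^2)\dot v=f:=-\theta_j\lambda E
\]
that vanishes for $\hat t\le-2j\Lambda$. Because $\partial_{\hat t}(ds)=-\kappa^2ds$, we have
\[
     \frac d{d\hat t}\int|\dot v|\,ds\le\int|f|\,ds.
\]
Hence $\int|\dot v|\,ds\lesssim\Lambda^3|x|^\beta$. The trombone has bounded geometry, and $x\partial_x$ commutes with the operator, so interior estimates give $\dot v=O_*(|x|^{\beta-1})$.

For large $C$, the functions $e^{C\hat t\pm\hat z}$ are strict supersolutions. Thus $|\dot v|\lesssim e^{2Cj\Lambda+2j\Lambda^2-|\hat z|}$, and similarly for its derivatives. In the region $|\hat z|\ge4j\Lambda^2$, this is smaller than any power of $|x|$. Replace $v$ by $v+\theta_{4j}\dot v$. By~\eqref{core-linear}, our supposition now holds with $\min(\beta+13,Q')$ in place of $\beta$ and $8j$ in place of $j$. After finitely many steps, $\lambda E=O_*(|x|^{Q'})$ throughout $\Cc$, and $v=O_*(|x|^{14})$.

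{\bf Step 3}: {\it Closing up.} We now have a curve in each slice $|x|\le x_1$, for all $t<0$ near $0$. If the chain is open, we join the two ends of each curve by an immersed arc that depends smoothly on $(x,t)$, up to $t=0$, and avoids a neighborhood of the origin. We then have an immersed tube. Its two boundary curves are regularly homotopic, through the slices at any negative time. So we can connect them by a second tube that stays away from the origin and is smooth up to $t=0$. The result is $\overline M(t)$. Assertions (1) and (2) hold by construction.

{\bf Step 4}: {\it The estimates.} A fold has bounded geometry at scale $w\approx d^2$, and on it $d^{3/2}\lesssim r\lesssim d^{1/20}$. The core has bounded geometry at scale $\lambda$, and there $r\approx|x|$. Assertion (3) follows.

For (4), note that $HV-|A|^2=2K+HE$, where $K$ is the Gauss curvature. The terms involving $E$ are bounded. On a fold, we have
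\begin{equation}\label{frame}
\begin{gathered}
    X_\sigma/w-G_\sigma\in P^1,\qquad X_x-\ee_x\in P^{0.95},\qquad wX_t+\ee_z\in P^1,\\
    X_{\sigma\sigma}\in P^2,\qquad X_{x\sigma}\in P^{1.95},\qquad X_{xx}\in P^{0.9}.
\end{gathered}
\end{equation}
Thus $K\in P^{-1.1}$ and $H\,\nu\cdot\ee_x\in P^{-1.05}$. Since $|\sigma|\le3L$, both are $O(d^{-1.2})$. In the core, \eqref{slow} shows that both are $O(|x|^{-3})$, which is again $O(d^{-1.2})$. Elsewhere they are bounded. Finally, $d^{-1.2}\le|t|^{-2/5}$.
\end{proof}

\section{The Linearized Equation}\label{linear-section}

In this section, we invert the operator
\[
     \Ll\psi=\partial_t\psi-\Delta\psi-|A|^2\psi
\]
on $\overline M$, where $\partial_t$ follows the normal motion. It is the linearization of the error under the displacement $\psi\nu$.

Given a weight $\omega$, we write $f=O_0(\omega)$ if the parabolic $C^{0,1/2}$ norm of $f$ on each cell is at most a constant times the supremum of $\omega$ on that cell. We define $O_2(\omega)$ in the same way, using the parabolic $C^{2,1/2}$ norm. When $\omega=r^J$, we denote the best constants by $\|f\|_{0,J}$ and $\|f\|_{2,J}$.

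The letter $N$ denotes various exponents that are \emph{independent of $J$ and $Q$}. For example, passing between cells and the natural scales of the folds or the sheets costs at most a factor of $r^{-N}$. Multiplicative constants may depend on $J$ and $Q$.

\begin{theorem}\label{inverse}
Let $J$ be a sufficiently large non-integer; how large does not depend on $Q$. Then there is a constant $C$ such that, for every $t_0<0$ sufficiently close to $0$, there is a linear operator $\Gg$ on functions on $\{\overline M(t):t_0\le t<0\}$ with
\[
     \Ll\Gg f=f,\qquad \|\Gg f\|_{2,\,3J/5}\le C\|f\|_{0,J}.
\]
\end{theorem}

\begin{proof}
Suppose $\|f\|_{0,J}\le1$. By reflecting in cells and using a partition of unity, we extend $f$ to times before $t_0$, with a bound independent of $t_0$. Proposition~\ref{local} below then gives a function $\psi$, which we cut off outside a fixed neighborhood of the singular point, such that
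\[
    \|\psi\|_{2,\,3J/5}\le C,\qquad \|f'\|_{0,J+1}\le C,\qquad\text{where $f'=f-\Ll\psi$.}
\]
Fix $r_1$ so small that $\|\chi(r/r_1)f'\|_{0,J}\le1/4$.

The rest of $f'$ is supported in $\{r\ge r_1\}$. The part of $\overline M$ in $\{r\ge r_1/4\}$ is smooth up to time $0$, so we may regard it as part of a closed surface with an operator that is smooth up to time $0$. On that surface, we solve $\Ll\psi'=(1-\chi(r/r_1))f'$ with zero data at time $t_0$. Then $\psi'$ is bounded in $C^{2,1/2}$, and the $C^{0,1/2}$ norms of $\psi'$ and $\nabla\psi'$ tend to $0$ as $t_0\to0$, uniformly in $f$. Set
\[
    \Gg_0f=\psi+(1-\chi(2r/r_1))\,\psi'.
\]
The error created by the last cutoff involves only $\psi'$ and $\nabla\psi'$. Thus $\|f-\Ll\Gg_0f\|_{0,J}\le1/2$ if $t_0$ is close to $0$. We take $\Gg=\Gg_0(\Ll\Gg_0)^{-1}$.
\end{proof}

\begin{proposition}\label{local}
Let $J$ be a large non-integer, and let $f=O_0(r^J)$. In a neighborhood of the singular point, there is a function $\psi$ such that
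\[
     \psi=O_2(r^{2J/3-N}),\qquad f-\Ll\psi=O_0(r^{J+1}).
\]
The neighborhood does not depend on $f$, the function $\psi$ depends linearly on $f$, and the implied constants are bounded by a multiple of $\|f\|_{0,J}$.
\end{proposition}

The proof has three parts: we solve on the sheets, then on the parts of the folds near $x=0$, and then everywhere else. Since the statement is local, we may cut off each forcing term outside a small neighborhood of the singular point.

We call a function {\bf remote} if it is supported in $\{|x|\ge|t|^{0.49}\}$ and is $O_0(|x|^{2J/3-N})$. Such a forcing term is too far from the plane $x=0$ to affect it appreciably in the time that remains. The first two parts of the proof reduce matters to remote forcing terms.

\begin{proof}[Proof of Proposition~\ref{local}, Part 1: the sheets]
Define a function $\theta$ on $\overline M$ as follows. Off the folds, $\theta=\chi(x^{10}/(z^2-t))$. On the folds, we multiply this by $1-\chi(\sigma)$. The support of $\theta$ is disjoint from the core. It consists of $n$ graphs over regions of the $xz$-plane, one near each sheet.

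Let $\Pp_i$ be the linearized operator of the $i$-th sheet, written in the coordinates $(x,z,t)$. Its coefficients are smooth in a full neighborhood of $(0,0,0)$. On the $i$-th graph, $\Ll=\Pp_i$ except on the folds. There the two graphing functions differ by $\tilde u\,(Y\mp\pi/2)$, so the coefficients of $\Ll-\Pp_i$ are $O_0(r^{-N}e^{-|\sigma|/2})$.

Regard $\theta f$ on the $i$-th graph as a function of $(x,z,t)$, extended by zero. By Lemma~\ref{taylor} and the Schauder estimates, there is a function $v_i=O_2(r^{J-N})$ such that $\Pp_iv_i-\theta f$ vanishes to as high an order as we wish. Let $\psi_1=\theta v_i$ on the $i$-th graph. Then $f-\Ll\psi_1=f_1+O_0(r^{J+1})$, where
\[
    f_1=(1-\theta^2)f-[\Ll,\theta]v_i-\theta(\Ll-\Pp_i)v_i.
\]
The function $f_1$ is $O_0(r^{J-N})$. In the region $x^{10}\le z^2-t$, it is supported on the folds and is $O_0(r^{J-N}e^{-|\sigma|/2})$.

Let $f_2=\chi(x/|t|^{0.49})f_1$. We claim that $f_1-f_2$ is remote. Indeed, where $x^{10}\ge z^2-t$, we have $r\approx|x|$. On the part of a fold where $|x|\ge|t|^{0.49}$, we have $r\lesssim|x|+|t|^{1/3}\lesssim|x|^{2/3}$.
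\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}, Part 2: the folds]
The function $f_2$ is supported on the folds, and we treat each fold separately. We work in the strip $|x|\le4|t|^{0.49}$. Let $\rho=(x^2-t)^{1/2}$ and $w_0(t)=w(0,t)$. In the strip,
\begin{equation}\label{strip}
    r\approx d\approx|t|^{1/3},\qquad d^{1.5}\lesssim\rho\lesssim d^{1.47},\qquad w/w_0=1+O(d^{1.4}).
\end{equation}
In this part of the proof, H\"older norms are taken on boxes of size $1\times w_0\times w_0^2$ in the coordinates $(\sigma,x,t)$.

We put the equation in divergence form. Let $g_{ij}$ be the metric in the coordinates $(\sigma,x)$, let $\sqrt g$ be its area element, and write $X_t=V\nu+T^iX_i$. Define $\Mm$ by $\Mm(\sqrt g\,\psi)=\sqrt g\,\Ll\psi$. Since $\partial_t\sqrt g=(\operatorname{div}T-HV)\sqrt g$,
\[
   \Mm\phi=\phi_t-\partial_i\bigl(g^{ij}\phi_j+(T^i-g^{ij}\partial_j\log\sqrt g)\,\phi\bigr)+(HV-|A|^2)\phi.
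\]
By~\eqref{frame},
\begin{gather*}
   w^2g^{\sigma\sigma}-1,\quad w^2T^\sigma-\tanh\sigma,\quad wg^{\sigma x},\quad wT^x,\quad
   \partial_\sigma\log\sqrt g\ \in P^{0.95},\\
   g^{xx}-1,\quad w\,\partial_x\log\sqrt g,\quad w^2(HV-|A|^2)\ \in P^{1.9}.
\end{gather*}
Note that $w\partial_x$ raises orders by $1.95$ and that $|\sigma|\le3L$. Consequently, in the strip,
\begin{equation}\label{split}
    \Mm=\Mm_0+w_0^{-2}(\partial_\sigma\Rr_1+\Rr_2),\qquad \Mm_0=\partial_t-\partial_x^2-w_0^{-2}\Jj,
\end{equation}
where
\begin{enumerate}[$\bullet$]
\item $\Rr_1\phi$ is a combination of $\phi$, $\phi_\sigma$, and $w_0\phi_x$ with coefficients $O(d^{0.9})$;
\item $\Rr_2\phi$ is a combination of $w_0\phi_x$ and $w_0\phi_{x\sigma}$ with coefficients $O(d^{0.9})$, and of $\phi$, $\phi_\sigma$, and $w_0^2\phi_{xx}$ with coefficients $O(d^{1.8})$.
\end{enumerate}
The rescaled derivatives of the coefficients obey the same bounds. Multiply the coefficients of $\Rr_1$ and $\Rr_2$ by $\chi(\sigma/L)\,\chi(x/(2|t|^{0.49}))$. Then~\eqref{split} defines $\Mm$ for all $(\sigma,x)\in\RR^2$. It agrees with the original operator where $|\sigma|\le L$ and $|x|\le2|t|^{0.49}$.

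\begin{claim*}
Let $q>0$ be a non-integer, and let $\omega=\rho^qe^{-|\sigma|/2}$. Suppose that $h=O_0(\omega)$ is supported in the strip. Then, for $t$ near $0$, there is a function $\phi$ that is $O_2(\omega)$ in the strip and for which $h-\Mm\phi$ is supported in the strip and is $O_0(\rho^{1/5}\omega)$.
\end{claim*}

To prove the claim, we first remove the integral of $h$. Let $\bar h=\frac1\pi\int h\,d\sigma$. By Lemma~\ref{taylor}, there is a solution $\xi(x,t)$ of $\xi_t-\xi_{xx}=\bar h$ with $|\xi|\lesssim\rho^{q+2}$. Interior $C^{1,1/2}$ estimates at scale $\rho$ give $\xi_x=O_0(\rho^{q+1})$. Schauder estimates at scale $w_0$ give $\xi=O_2(\rho^{q+2})$. Let $\phi_1=\xi\sech\sigma$. Then $\Mm_0\phi_1=\bar h\sech\sigma$, so
\[
    h-\Mm\phi_1=F_\sigma-w_0^{-2}\Rr_2\phi_1,\qquad
    F=\int_{-\infty}^\sigma(h-\bar h\sech)-w_0^{-2}\Rr_1\phi_1.
\]
By~\eqref{strip}, $\rho/w_0\lesssim d^{-0.53}$. Therefore
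\[
    w_0^{-2}\Rr_2\phi_1=O_0\bigl((d^{0.9-0.53}+d^{1.8-1.06})\,\omega\bigr)=O_0(d^{0.37}\omega),
\]
while $F$ and $F_\sigma$ are $O_0(d^{0.9-1.06}\omega)$ and hence $O_0(|t|^{-0.06}\omega)$.

Next, let $\Psi$ be the solution with zero initial data of
\[
    \Psi_t-\Psi_{xx}-w_0^{-2}(\Psi_{\sigma\sigma}+\Psi_\sigma\tanh\sigma)=F.
\]
We have
\[
    -(\partial_\sigma^2+\tanh\sigma\,\partial_\sigma)\sech^{1/2}\sigma
    =\bigl(\tfrac14\tanh^2\sigma+\tfrac12\sech^2\sigma\bigr)\sech^{1/2}\sigma\ge\tfrac14\sech^{1/2}\sigma.
\]
Also, $w_0^{-2}\approx|t|^{-4/3}$ is much larger than $|t|^{-1}$, and $|t|^{-1}\ge\rho^{-2}$. So for $t$ near $0$, a multiple of $w_0^2|t|^{-0.06}\rho^q\sech^{1/2}\sigma$ is a barrier for $\Psi$. The function $\phi_2=\Psi_\sigma$ solves $\Mm_0\phi_2=F_\sigma$. Applying the Schauder estimates first to $\Psi$ and then to $\phi_2$, we get $\phi_2=O_2(w_0^2d^{-0.18}\omega)$ in the strip. Hence $(\Mm-\Mm_0)\phi_2=O_0(d^{0.72}\omega)$. Altogether,
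\[
     h-\Mm(\phi_1+\phi_2)=O_0(d^{0.37}\omega).
\]
Since $d\lesssim\rho^{2/3}$, this proves the claim.

By~\eqref{strip}, $\sqrt g\,f_2=O_0(\rho^qe^{-|\sigma|/2})$ for an irrational $q\ge2J/3-N$. Applying the claim finitely many times, we obtain a function $\phi$ that is $O_2(\rho^qe^{-|\sigma|/2})$ in the strip and for which $\sqrt g\,f_2-\Mm\phi$ vanishes to as high an order as we wish. Let
\[
    \psi_2=\chi(2\sigma/L)\,\chi(x/|t|^{0.49})\,\phi/\sqrt g.
\]
Then $\psi_2=O_2(r^{2J/3-N})$. The errors caused by the first cutoff are supported in $|\sigma|\ge L/2$, so they vanish to infinite order. Those caused by the second cutoff are remote, because $\rho\approx|x|$ on their support. Thus $f_2-\Ll\psi_2$ is the sum of a remote function and a function that is $O_0(r^{J+1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}, Part 3: remote forcing]
Let $h$ be remote, say $h=O_0(|x|^q)$ with $q=2J/3-N$. Use a dyadic partition of unity to write $h=\sum h_k$, where $h_k$ is supported in $2^{-k-1}\le|x|\le2^{-k+1}$. Then $h_k$ vanishes for $t\le-\tau_k$, where
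\[
    \tau_k=(2^{1-k})^{1/0.49}.
\]
Let $v_k$ be the solution of $\Ll v_k=h_k$ on the closed surfaces $\overline M(t)$ that vanishes for $t\le-\tau_k$.

For any positive function $\omega=\omega(x)$, Kato's inequality and the first variation of area give
\[
   \frac d{dt}\int|v_k|\,\omega\le\int|h_k|\,\omega
   +\int|v_k|\Bigl(\omega''|\nabla x|^2+\omega'(H+V)\,\nu\cdot\ee_x+(|A|^2-HV)\,\omega\Bigr).
\]
Take
\[
    \omega=\exp\bigl(2^{-k}\tau_k^{-1/2}\chi(2^{k+2}x)\bigr).
\]
Then $\omega=1$ on the support of $h_k$, and $\omega\ge\exp(c\,2^{k/49})$ for $|x|\le2^{-k-2}$, with $c>0$. By~\eqref{integrable}, the expression in parentheses is at most
\[
    C\bigl(\tau_k^{-1}+\tau_k^{-1/2}|t|^{-2/5}\bigr)\,\omega.
\]
The coefficient of $\omega$ has uniformly bounded integral over $[-\tau_k,0]$. The area of $\overline M(t)$ is bounded. So Gronwall's inequality gives
\[
     \int_{\overline M(t)}|v_k|\,\omega\lesssim2^{-kq}\qquad\text{for all $t<0$.}
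\]

In the region $|x|\ge2^{-k-5}$, the geometry is bounded at a scale comparable to $2^{-100k}$. By interior estimates, $v_k=O_2(2^{-k(q-N)})$ for $|x|\ge2^{-k-4}$. In the region $2^{-k-4}\le|x|\le2^{-k-3}$, the same holds with an extra factor of $\exp(-c\,2^{k/49})$. Let
\[
     \psi_3=\sum_k\bigl(1-\chi(2^{k+4}x)\bigr)\,v_k.
\]
Only terms with $2^{-k}\le16|x|$ contribute at a given point, so $\psi_3=O_2(r^{q-N})$. The function $h-\Ll\psi_3$ consists of the errors caused by the cutoffs. Because of the exponential factor, it vanishes to infinite order in $|x|$.

Now let $h$ be the sum of the remote functions left over from Parts 1 and 2. Then $\psi=\psi_1+\psi_2+\psi_3$ has the required properties.
\end{proof}

\section{The Exact Flow}\label{exact-section}

\begin{proof}[Proof of Theorem~\ref{main}]
The normal graph of a small function $\psi$ over $\overline M(t)$ moves by mean curvature if and only if
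\begin{equation}\label{nonlinear}
     \Ll\psi=-E+\Nn(\psi).
\end{equation}
Here $\Nn(\psi)$ is a smooth function of the point and of $\psi$, $\nabla\psi$, and $\nabla^2\psi$, and it vanishes to second order at $\psi=0$. Let $\|\psi\|'$ be the norm $\|\psi\|_{2,\,3J/5}$ with the terms involving $\partial_t\psi$ omitted. By Theorem~\ref{approximate}(3), if $\|\psi\|'$ and $\|\psi'\|'$ are small, then
\[
   \|\Nn(\psi)-\Nn(\psi')\|_{0,\,6J/5-N}\le C\,(\|\psi\|'+\|\psi'\|')\,\|\psi-\psi'\|'.
\]
Fix a non-integer $J$ so large that Theorem~\ref{inverse} applies, that $6J/5-N\ge J$, and that $3J/5>300$. Then fix $Q$ much larger than $J$.

We seek a solution on $[t_0,0)$ of the form $\psi=-tE+\Gg f$. Since $\Ll(-tE)=-E-t\Ll E$, equation~\eqref{nonlinear} becomes
\begin{equation}\label{fixed}
     f=t\Ll E+\Nn(-tE+\Gg f).
\end{equation}
By Theorem~\ref{approximate}(3), both $\|t\Ll E\|_{0,J}$ and $\|tE\|'$ tend to $0$ as $t_0\to0$. The norm of $\Gg$ stays bounded. So for $t_0$ near $0$, the right side of~\eqref{fixed} is a contraction of a small ball for the norm $\|\cdot\|_{0,J}$. The fixed point gives a solution
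\begin{equation}\label{small}
     \psi=O_2(r^{300})
\end{equation}
of~\eqref{nonlinear}. Let $M(t)$ be its normal graph. This is a mean curvature flow of immersed tori, and it is smooth for $t_0<t<0$ by parabolic regularity.

We now verify the three assertions. After the rescaling~\eqref{rescale}, a compact subset of $\RR^3\times(-\infty,0]$ corresponds, for large $j$, to a subset of the core. On that subset, $\lambda(x)/\lambda_j\to1$, the variable $\hat t$ converges to the rescaled time, and $r\approx x_j$. By Theorem~\ref{approximate}(2), the rescalings of $\overline M$ converge there to $\RR\times\Gamma_t$. By~\eqref{small}, the rescalings of $M$ converge to the same limit in $C^2$, and hence smoothly by interior estimates. This proves (1).

Away from the origin, the curvature of $M(t)$ stays bounded. In any region $x^2+y^2+z^2\le R^2|t|$, for $t$ near $0$, the surface $\overline M(t)$ consists of the $n$ sheets. These satisfy $u_i=O(r^2)$ by~\eqref{sheet}. Together with~\eqref{small}, this proves (2).

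Finally, the curvature is $O(d^{-2})$ on the folds and in the core, and it is bounded elsewhere. We have $d^{-2}\le|t|^{-2/3}$. At the tip of a fold in the slice $x=0$, the curvature is comparable to $1/w_0\approx|t|^{-2/3}$. This proves (3).
\end{proof}

\appendix

\section{Antiderivatives, Taylor Polynomials, and Ends}

This appendix contains three elementary facts that were used above. The first two rest on the classical device of subtracting a Taylor polynomial at each dyadic scale; compare~\cite{Han}.

\begin{lemma}\label{antiderivative}
If $f\in S^\alpha$ and $0<\alpha'<\alpha$, then there is an $F\in S^{\alpha'+3}$ with $F_t=f$.
\end{lemma}

\begin{proof}
After decreasing $\alpha$ slightly, we may assume that $q=20(\alpha+3)$ is not an integer. We will find $F\in S^{\alpha+3}$. Write $f=\sum f_k$, where $f_k$ is supported in $2^{-k-1}\le d\le2^{-k+1}$, and let $F_k=\int_{-\infty}^tf_k\,dt$. Put $R_k=2^{-k/20}$. Then $|\partial_x^jF_k|\lesssim R_k^{q-j}$. Moreover, $F_k=0$ where $d\ge2^{-k+1}$, and $F_k(x,t)=F_k(x,0)$ where $d\le2^{-k-1}$.

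Let $p_k(x)$ be the Taylor polynomial of $F_k(\cdot,0)$ at $0$ of degree $\lfloor q\rfloor$, and set $F=\sum(F_k-p_k)$. Fix a point, and let $R=d^{1/20}$, so that $|x|\le R$. If $R_k\gg R$, then
\[
    |\partial_x^j(F_k-p_k)|\lesssim R^{q-j}\,(R/R_k)^{\lceil q\rceil-q}.
\]
If $R_k\lesssim R$, then
\[
    |\partial_x^j(F_k-p_k)|\lesssim R^{q-j}\,(R_k/R)^{q-\lfloor q\rfloor}.
\]
Summing gives $|\partial_x^jF|\lesssim R^{q-j}$. The bounds on time derivatives follow from $F_t=f$.
\end{proof}

\begin{lemma}\label{taylor}
Let $\Pp$ be a linear, uniformly parabolic operator of second order on $\RR^l\times[-4,0]$ whose coefficients have bounded derivatives of all orders. Let $\rho$ be the parabolic distance to $(0,0)$, and let $q>0$ be a non-integer. Suppose that $h$ is locally H\"older continuous for $t<0$, is supported in $\{\rho\le1\}$, and satisfies $|h|\le\rho^q$.

Then for every $q'$ there is a function $v$, depending linearly on $h$, with the following properties on $\{\rho\le1\}$. We have $|v|\le C\rho^{q+2}$, and $\Pp v-h$ is a smooth function, with each derivative bounded independently of $h$, that vanishes to order at least $q'$ at $(0,0)$. If $\Pp$ is the heat operator, we may take $\Pp v=h$.
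\end{lemma}

\begin{proof}
In counting degrees and orders, we give $t$ weight $2$. Write $h=\sum h_k$, with $h_k$ supported in $2^{-k-1}\le\rho\le2^{-k+1}$. Let $v_k$ be the bounded solution of $\Pp v_k=h_k$ with zero initial data. Since $h_k$ vanishes for $t\le-4^{1-k}$, the maximum principle gives $|v_k|\lesssim2^{-k(q+2)}$.

On $\{\rho<2^{-k-1}\}$, the function $v_k$ solves the homogeneous equation, so it is smooth there. Let $p_k$ be its Taylor polynomial at $(0,0)$ of degree $\lfloor q+2\rfloor$. By interior estimates,
\[
   |v_k-p_k|\lesssim2^{-k(q+2)}\min\bigl\{(2^k\rho)^{\lceil q+2\rceil},\ (2^k\rho)^{\lfloor q+2\rfloor}\bigr\}.
\]
Thus $v=\sum(v_k-p_k)$ satisfies $|v|\lesssim\rho^{q+2}$. Also, $p=\sum p_k$ is a polynomial with bounded coefficients, and $\Pp v-h=-\Pp p$.

Near $(0,0)$ we have $\Pp p_k=\Pp(p_k-v_k)$, so $\Pp p$ vanishes to order greater than $q$. If $\Pp$ is the heat operator, then $\Pp p$ is a polynomial of degree less than $q$, and so it is zero. In general, the principal part of $\Pp$ at $(0,0)$ maps the homogeneous polynomials of degree $j+2$ onto those of degree $j$. So by adding to $v$ finitely many homogeneous polynomials of degree greater than $q+2$, we can make $\Pp v-h$ vanish to order $q'$.
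\end{proof}

\begin{lemma}\label{ends}
Consider an end of a noncompact trombone, and let $y=a$ be the corresponding asymptote of $\Gamma^*_t$. There is an $\epsilon>0$ such that, along that end, $y-a$ and all of its derivatives are $O(e^{-\epsilon|z|})$, uniformly for $t\le0$.
\end{lemma}

\begin{proof}
We may assume that $z\to+\infty$ along the end. For $t\ll0$, its part in $\{z\ge0\}$ is exponentially close to the static line $y=a$. Choose a point on this part that follows the normal motion. Its $z$-coordinate stays bounded for all $t\le0$. On the half-curve beyond that point, $|y-a|\le Ce^{\delta t}$ for some $\delta>0$.

The coordinate functions solve the heat equation on $\Gamma_t$, and $|\partial_sz|\le1$. Hence $e^{\delta t-\sqrt\delta\,z}$ is a supersolution of the heat equation. The maximum principle, applied from an initial time tending to $-\infty$, gives $|y-a|\le Ce^{\delta t-\sqrt\delta\,z}$. The bounds on the derivatives follow from interior estimates.
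\end{proof}

\end{document}
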